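\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}

\newcommand\F{\mathbb F}
\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\newcommand\A{\mathbb A}
\newcommand\J{\mathbb J}
\newcommand\bP{\mathbb P}
\newcommand\Gm{\mathbb G_m}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\Fl{\mathcal Fl}
\newcommand\Gr{\mathcal Gr}
\newcommand\tW{\tilde W}
\newcommand\tS{\tilde S}
\newcommand\pc{\preceq}
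\newcommand\vph{\varphi}
\newcommand\vt{\vartheta}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{exam}[theo]{Example}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\numberwithin{equation}{section}

\begin{document}
\title{Affine Deligne-Lusztig Varieties as Cores of Moduli Spaces of Shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in equal characteristic every basic affine Deligne-Lusztig variety of an unramified group, divided by an explicit discrete group, carries the entire cohomology of a moduli stack of shtukas on the projective line.
This holds integrally and is compatible with the Ekedahl-Oort and Newton stratifications.
In the superbasic case the stack parametrizes pure Anderson $t$-motives.
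We classify the pure $t$-motives of coprime rank and dimension by means of semi-modules.
In the minuscule case this gives an affine paving of their moduli space, and determines its cohomology, its Chow groups and its number of points.
\end{abstract}

\section{Introduction}
\label{introduction}
Affine Deligne-Lusztig varieties go back to Rapoport \cite{Rapoport}.
They describe isogeny classes in the special fibers of Shimura varieties and of moduli stacks of shtukas, and in the basic case they uniformize the closed Newton stratum (\cite{RZ}, \cite{AH}).
A main reason to describe this stratum is to learn about the moduli space around it.

Let $k=\overline{\F}_q$, $F=\F_q((t))$, $L=k((t))$ and $\cO=k[[t]]$, and let $\sigma$ be the Frobenius of $L/F$.
Let $G$ be a connected reductive group over $\F_q$.
Every unramified group over $F$ comes from such a group.
Put $K=G(\cO)$ and $\Gr=G(L)/K$.
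For a dominant cocharacter $\mu$ and $b\in G(L)$, one defines
$$X_\mu(b)=\{gK\in \Gr\mid g^{-1}b\sigma(g)\in Kt^\mu K\},\qquad X_{\pc\mu}(b)=\bigcup_{\mu'\pc\mu}X_{\mu'}(b).$$
The $\sigma$-centralizer $J_b(F)$ of $b$ acts on both varieties.

Explicit descriptions of these varieties rest on two stratifications.
One is the Ekedahl-Oort stratification, used by G\"ortz and He \cite{GH15} in the cases of Coxeter type.
The other is the $\J$-stratification of Chen and Viehmann \cite{CV}.
For $G=\GL_n$ and $b$ superbasic, the latter is the semi-module stratification of de Jong and Oort \cite{JO} and Viehmann \cite{Viehmann}, and it is an affine paving if $\mu$ is minuscule.
Shimada \cite{Shimada} proved that it refines the Ekedahl-Oort stratification only for a short list of $\mu$.
These results concern the basic locus alone.
In general this locus has large codimension, and it accounts for only a small part of the cohomology of the ambient space.

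The purpose of this paper is to show that, for every $G$, every $\mu$ and every basic $b$, there is a natural ambient space whose cohomology is entirely that of its basic locus.
Fix two opposite Borel subgroups of $G$.
Let $I\subset K$ be the inverse image of the first one, and let $N\subset G(k[t^{-1}])$ be the inverse image of the unipotent radical of the second one under evaluation at $t=\infty$.
We choose for $b$ a lift of a length $0$ element of the Iwahori-Weyl group, and set
$$\cM=[N\backslash(\Gr\times Nb)],\qquad a\cdot(gK,x)=(agK,\,ax\sigma(a)^{-1}).$$
This is the moduli stack of $G$-shtukas on $\bP^1$ with one leg at $0$ and a basic leg at $\infty$.
The element $g^{-1}x\sigma(g)$ defines substacks $\cM_\mu\subseteq\cM_{\pc\mu}$, an Ekedahl-Oort stratification and a Newton stratification.
The stack $\cM_\mu$ is smooth of dimension $\langle 2\rho,\mu\rangle$, where $2\rho$ is the sum of the positive roots.
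Put $\Gamma=N(k)\cap J_b(F)$.
This group is trivial in the superbasic case.
Let $l$ be a prime not dividing $q$, and let $\Lambda=\Z/l^r$.

\begin{thm}[See Proposition \ref{uniformization} and Theorem \ref{main theo}]
\label{thmA}
The basic locus of $\cM_{\pc\mu}$ is $[\Gamma\backslash X_{\pc\mu}(b)]$, and restriction is an isomorphism
$$H^*(\cM_{\pc\mu},\Lambda)\xrightarrow{\ \sim\ }H^*([\Gamma\backslash X_{\pc\mu}(b)],\Lambda).$$
More generally, let $Z\subseteq\cM_{\pc\mu}$ be any closed union of intersections of Ekedahl-Oort strata with Newton strata.
Then restriction from $Z$ to its basic locus is an isomorphism on cohomology.
The same holds at every parahoric level.
\end{thm}

Thus $\cM$ is to an affine Deligne-Lusztig variety what a Slodowy variety is to a Springer fiber.
Our model is the work of Bezrukavnikov, Boixeda Alvarez, McBreen and Yun \cite{BBMY}, who placed homogeneous affine Springer fibers inside moduli spaces of Higgs bundles on $\bP^1$.
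In both earlier situations a $\Gm$-action contracts the ambient space.
That action does not commute with $\sigma$, so it is not available on $\cM$.
With rational coefficients, a comparison of this kind is suggested by the description of the cohomology of shtukas as a categorical trace (\cite{AGKRRV}, \cite{Zhu}), which we do not use.

Now let $G=\GL_n$, and let $b$ be superbasic of slope $m/n>0$.
Then $\cM$ parametrizes Anderson's pure $t$-motives of rank $n$ and dimension $m$ \cite{Anderson}, as soon as $\mu$ has non-negative entries.
These are function field analogues of abelian varieties, and for $m=1$ they are the Drinfeld modules.
Hartl \cite{Hartl} constructed moduli stacks for them.
The dimension of these stacks and many explicit families are known (see \cite{GL}).
To our knowledge, neither a classification nor the Betti numbers were known for $2\le m\le n-2$.

We show that semi-modules classify all these motives, and not only the basic ones.
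A semi-module for $m,n$ is a non-empty set $A\subset\Z$ which is bounded below and stable under adding $m$ and $n$.
Consider the vector space with basis $(f_i)_{i\in\Z}$, filtered by $\deg f_i=i$, with the operator $zf_i=f_{i+n}$.
Let $Y_A$ be the variety of $z$-stable subspaces which contain $f_i$ for all $i\in m+A$ and whose set of degrees is $A$.
Its definition involves no Frobenius.

\begin{thm}[See Theorem \ref{normal form} and Corollary \ref{classification}]
\label{thmB}
Let $m,n$ be coprime positive integers.
Let $E\supseteq\F_q$ be an algebraically closed field, with any characteristic $t\mapsto\vt\in E$.
There is an explicit bijection
$$\left\{\begin{array}{c}\text{pure $t$-motives over $E$}\\ \text{of rank $n$ and dimension $m$}\end{array}\right\}\Big/\cong\quad\longleftrightarrow\quad\bigsqcup_A Y_A(E)/\F_{q^n}^\times,$$
where $A$ runs over the finitely many semi-modules for $m,n$ up to translation.
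\end{thm}

Suppose that $m<n$ and that $t$ acts on the Lie algebra by the scalar $\vt$.
This is the case $\mu=\omega_m=(1^m,0^{n-m})$, analogous to the signature $(m,n-m)$ for unitary Shimura varieties.
Let $\cA\to\A^1=\Spec\F_q[\vt]$ be the moduli space of such motives, with a marking at $\infty$ which removes the group $\F_{q^n}^\times$.
Let $c_i$ be the number of Young diagrams with $i$ boxes which fit in the right triangle with legs $m$ and $n-m$.
Let $X_{\omega_m}(b)^\circ$ be the part of $X_{\omega_m}(b)$ where $\det g$ has valuation $0$.

\begin{thm}[See Theorem \ref{paving}]
\label{thmC}
Let $0<m<n$ be coprime.
\begin{enumerate}[(i)]
\item The space $\cA$ is smooth over $\A^1$ of relative dimension $m(n-m)$.
It is paved by $\frac1n\binom nm$ affine spaces over $\A^1$.
They correspond to the semi-module strata of $X_{\omega_m}(b)^\circ$, and have the complementary dimensions.
\item Every geometric fiber $\cA_\vt$ is irreducible and rational, and there is a ring isomorphism
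$$H^*(\cA_\vt,\Z_l)\cong H^*(X_{\omega_m}(b)^\circ,\Z_l).$$
The odd cohomology vanishes, and $H^{2i}(\cA_\vt,\Z_l)$ and $\mathrm{CH}^i(\cA_\vt)$ are free of rank $c_i$.
\item For $\vt\in\F_{q^s}$, the isomorphism classes of such pure motives over $\F_{q^s}$ satisfy
$$\sum_M\frac1{|\Aut M|}=\sum_i c_i\,q^{s(m(n-m)-i)}.$$
\end{enumerate}
\end{thm}

To prove Theorem \ref{thmA}, we stratify $\cM$ by the type of the underlying bundle, that is, by the $N$-orbits.
These are opposite to the $I$-orbits, which define the semi-module stratification in the superbasic case.
The Frobenius disappears on each stratum, so hyperbolic localization applies there.
It shows that an $N$-orbit contributes to the cohomology only if the opposite $I$-orbit meets the affine Deligne-Lusztig variety.
The Deligne-Lusztig reduction method then separates the Newton strata from each other.
The group $N$ has no counterpart in mixed characteristic, and we make no claim about Shimura varieties over number fields.

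The paper is organized as follows.
In \S\ref{preliminaries} we collect the results that we quote.
In \S\ref{shtukas} we define the moduli stacks and identify their basic loci.
Theorem \ref{thmA} is proved in \S\ref{Newton}.
In \S\ref{motives} we turn to the superbasic case and prove Theorems \ref{thmB} and \ref{thmC}.

\section{Preliminaries}
\label{preliminaries}
We retain the notation of \S\ref{introduction}.

\subsection{Notation}
\label{notation}
Let $LG$ be the loop group over $k$.
We view $I$ and $N$ as subgroups of $LG$, and both are formally smooth.
For a $k$-algebra $R$, the map $\sigma$ acts on $LG(R)=G(R((t)))$ through the $q$-th power map of $R$.

Let $T$ be the intersection of the two Borel subgroups.
Let $\tW=W_a\rtimes\Omega$ be the Iwahori-Weyl group, with simple affine reflections $\tS$, length function $\ell$ and Bruhat order $\le$.
We lift elements of $\tW$ to the normalizer of $T$ in $G(k[t^{\pm1}])$ and denote the lifts by the same letters.
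Throughout, $b$ is a lift of an element of $\Omega$.
Every basic $\sigma$-conjugacy class contains such an element.
It normalizes $I$ and $N$, so both groups are stable under
$$\theta(g)=b\sigma(g)b^{-1}.$$

Let $\Fl=LG/I$, $\Fl_y=IyI/I$ and $\Fl^y=NyI/I$.
We use the following standard facts (see \cite{Faltings} and \cite[\S3]{CHL}).
The $\Fl_y$ and the $\Fl^y$ give two decompositions of $\Fl$.
The closure $\Fl_{\le y}$ of $\Fl_y$ is $\bigcup_{z\le y}\Fl_z$, and the closure of $\Fl^y$ is $\bigcup_{z\ge y}\Fl^z$.
The group $N_y=N\cap yIy^{-1}$ is connected and unipotent of dimension $\ell(y)$.
With $N^y=N\cap yNy^{-1}$, multiplication $N^y\times N_y\to N$ is an isomorphism.
In particular $N^y$ acts simply transitively on $\Fl^y$.

A rational point inside the base alcove defines an action of $\Gm$ on $\Fl$, through $T$ and loop rotation.
Its fixed points are the $yI$.
The attracting set of $yI$ is $\Fl_y$, and its repelling set is $\Fl^y$.
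Each translate $y\Fl_w$ is stable under this action.

For $G=\GL_n$, let $v_0,\ldots,v_{n-1}$ be the standard basis and set $v_{i+n}=tv_i$.
We take for $I$ the stabilizer of the lattices spanned by $\{v_j\mid j\ge i\}$.
Then $N$ consists of the automorphisms of $k[t^{\pm1}]^n$ which send each $v_i$ to $v_i$ plus a combination of the $v_j$ with $j<i$.
The element $\tau\colon v_i\mapsto v_{i+1}$ generates $\Omega$, and the superbasic case is $b=\tau^m$ with $m$ coprime to $n$.
In this case $J_b(F)\subseteq\bigcup_j\tau^jI$.
Since the orbits $\Fl^y$ are disjoint and $N\cap I=\{1\}$, it follows that $\Gamma=\{1\}$.

\subsection{Affine Deligne-Lusztig Varieties}
Write $\inv(gI,g'I)=w$ if $g^{-1}g'\in IwI$, and set
$$X_w(b)=\{gI\in\Fl\mid \inv(gI,b\sigma(g)I)=w\},\qquad X_{\le w}(b)=\bigcup_{w'\le w}X_{w'}(b).$$
These are reduced schemes, locally of finite type, and $J_b(F)$ has finitely many orbits on their irreducible components \cite{HV20}.

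For $J\subseteq\tS$, write $w\to_J w'$ if $w'$ is reached from $w$ by finitely many steps $u\mapsto su\sigma(s)$ with $s\in J$, none of which increases the length.

\begin{theo}
\label{minimal}
For every $w\in\tW$ there is $w'$ with $w\to_{\tS}w'$ such that $Iw'I$ lies in a single $\sigma$-conjugacy class of $G(L)$.
\end{theo}
\begin{proof}
By \cite[Theorem 2.10]{HN}, one can reach an element of minimal length in the $\sigma$-conjugacy class of $w$.
Such an element has the required property by \cite[Theorem 3.5]{He14}.
\end{proof}

Let $J\subset\tS$ be a $\sigma$-stable subset generating a finite group $W_J$, and let $P\supseteq I$ be the corresponding parahoric subgroup.
Let ${}^J\tW$ be the set of elements which are minimal in their coset in $W_J\backslash\tW$.
For $w\in{}^J\tW$, put $G_w=\{g^{-1}h\sigma(g)\mid g\in P,\ h\in IwI\}$.
For $P=K$ these sets define the Ekedahl-Oort strata, and we use this name for every $P$.

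\begin{theo}
\label{EO}
The sets $G_w$ form a partition of $G(L)$.
The closure of $G_w$ is the union of $G_w$ and finitely many $G_{w'}$ with $\ell(w')<\ell(w)$.
For every $u\in\tW$ there is $u'$ with $u\to_Ju'$ such that $Iu'I$ lies in a single $G_w$.
\end{theo}
\begin{proof}
See \cite[\S\S3.1--3.3]{GH15} and \cite[Proposition 2.6]{He11}.
\end{proof}

\subsection{Hyperbolic Localization}
We need Braden's theorem in the following form.

\begin{theo}
\label{Braden}
Let $Y\subset\Fl$ be a $\Gm$-stable projective subvariety, and let $\cK$ be a $\Gm$-equivariant constructible complex of $\Lambda$-modules on $Y$.
For $z\in\tW$, let $i_z$ be the inclusion of $Y\cap\Fl_z$ in $Y$.
Then
$$R\Gamma_c(Y\cap\Fl^z,\cK)\cong R\Gamma(Y\cap\Fl_z,i_z^!\cK).$$
\end{theo}
\begin{proof}
See \cite{Braden} and \cite[Theorem 2.6]{Richarz}.
\end{proof}

\subsection{Acyclic Subsets}
We use the six operations for algebraic stacks from \cite{LO}.
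Let $\cX$ be an algebraic stack, locally of finite type over $k$.
For a locally closed subset $j\colon Z\hookrightarrow\cX$, set
$$C(Z)=R\Gamma(\cX,j_!\Lambda).$$
This is the cohomology of $\overline Z$ relative to $\overline Z\setminus Z$.
It is $R\Gamma(Z,\Lambda)$ if $Z$ is closed, and $R\Gamma_c(Z,\Lambda)$ if $\overline Z$ is a proper scheme.
We call $Z$ {\it acyclic} if $C(Z)=0$.

\begin{lemm}
\label{acyclic}
Let $p\colon\cY\to\cX$ be proper and representable.
\begin{enumerate}[(i)]
\item If $Z'\subseteq Z$ is closed, there is an exact triangle $C(Z\setminus Z')\to C(Z)\to C(Z')$.
\item If a closed subset $Z'$ of $p^{-1}(Z)$ meets every geometric fiber over $Z$ in exactly one point, then $C(Z')\cong C(Z)$.
\item If $p$ is a bundle of flag varieties with connected structure group, then $p^{-1}(Z)$ is acyclic if and only if $Z$ is.
\end{enumerate}
\end{lemm}
\begin{proof}
Part (i) is the usual triangle, and (ii) follows from proper base change.
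In (iii), the sheaves $R^ip_*\Lambda$ are constant and free, and $R^0p_*\Lambda=\Lambda$.
The Leray spectral sequence shows that $C(Z)=0$ implies $C(p^{-1}(Z))=0$.
It also shows that the lowest non-zero cohomology group of $C(Z)$, if there is one, survives in $C(p^{-1}(Z))$.
\end{proof}

\section{Shtukas on the Projective Line}
\label{shtukas}
\subsection{The Moduli Stacks}
The quotient $\Bun^P=[N\backslash LG/P]$ is the stack of $G$-bundles on $\bP^1$ with level $P$ at $0$ and a reduction to a maximal unipotent subgroup at $\infty$ (cf.\ \cite[\S1]{HNY}).
Set
$$\cM^P=[N\backslash(LG/P\times Nb)],\qquad a\cdot(gP,x)=(agP,\,ax\sigma(a)^{-1}).$$
Let $\Sigma\subset LG/P$ be a $P$-stable subvariety of finite type, and let $\bar P$ be a finite-dimensional quotient through which $P$ acts on it.
Let $\cM^P(\Sigma)$ be the substack defined by $g^{-1}x\sigma(g)P\in\Sigma$.
This element gives a morphism
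$$\epsilon\colon\cM^P(\Sigma)\to[\bar P\backslash\Sigma].$$
The next lemma is the usual local model argument (cf.\ \cite[Theorem 2.20]{Varshavsky}).

\begin{lemm}
\label{local model}
The stack $\cM^P(\Sigma)$ is Deligne-Mumford and of finite type over $\Bun^P$, and $\epsilon$ is smooth.
If $\Sigma$ is smooth of pure dimension $d$, then so is $\cM^P(\Sigma)$.
\end{lemm}
\begin{proof}
The map $gP\mapsto b\sigma(g)P$ induces an endomorphism $\Phi$ of $\Bun^P$.
The stack $\cM^P(\Sigma)$ classifies a bundle $\cE$ with a modification at $0$, of type $\Sigma$, from $\cE$ to $\Phi(\cE)$.
It is therefore the pullback of a bounded Hecke stack along the graph of $\Phi$.
So it is algebraic and of finite type over $\Bun^P$.

Let $\mathfrak a\subset R$ be an ideal of square zero.
The $q$-th power map of $R$ factors through $R/\mathfrak a$.
So for a point over $R/\mathfrak a$, the bundle $\Phi(\cE)$ has a canonical lift to $R$, and lifting the point amounts to lifting the modification of this bundle.
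Locally, such modifications form the variety $\{h^{-1}P\mid hP\in\Sigma\}$.
This proves that there are no infinitesimal automorphisms, and it proves the last assertion.

For the smoothness of $\epsilon$ we work \'etale locally.
The point is then given by $\bar g\in LG(R/\mathfrak a)$ and $\bar x\in N(R/\mathfrak a)b$.
A lift of its image is given by some $h\in LG(R)$ lifting $\bar g^{-1}\bar x\sigma(\bar g)$.
Let $g'\in LG(R)$ be the canonical lift of $\sigma(\bar g)$.
Choose a lift $x\in N(R)b$ of $\bar x$, and put $g=xg'h^{-1}$.
Then $g$ lifts $\bar g$.
Hence $\sigma(g)=g'$ and $g^{-1}x\sigma(g)=h$.
\end{proof}

For $w\in{}^J\tW$, the {\it Ekedahl-Oort stratum} $\cM^P_w$ is the locus where $g^{-1}x\sigma(g)\in G_w$.
For a $\sigma$-conjugacy class $[c]$, the {\it Newton stratum} $\cN_{[c]}$ is the locus where $x\in[c]$.
The union of the $\cN_{[c']}$ with $[c']\le[c]$ is closed (\cite[Theorem 3.6]{RR}, \cite[Theorem 7.3]{HaV}).
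All elements of $Nb$ have the Kottwitz point of $b$, so $\cN_{[b]}$ is the basic locus, and it is closed.
Every subset $Z$ to which we apply $C$ lies in some $\cM^P(\Sigma)$ with $\Sigma$ closed.
We form $C(Z)$ there, and the result does not depend on $\Sigma$.

We write $\cM=\cM^K$ and $\cS=\cM^I$.
We also write $\cS_w=\cM^I(\Fl_w)$ and $\cS_{\le w}=\cM^I(\Fl_{\le w})$.
The projection $\pi\colon\cS\to\cM^P$ is a bundle with fiber $P/I$.

\subsection{The Basic Locus}
The following is an instance of Rapoport-Zink uniformization (cf.\ \cite{Hartl}, \cite{AH}), with class number one.
We give a direct proof.

\begin{prop}
\label{uniformization}
Let $\Sigma$ be closed, and let $X=\{gP\mid g^{-1}b\sigma(g)P\in\Sigma\}$ with its reduced structure.
Then $gP\mapsto(gP,b)$ defines a closed immersion
$$\iota\colon[\Gamma\backslash X]\to\cM^P(\Sigma)$$
whose image is the basic locus.
\end{prop}
\begin{proof}
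Since $\theta$ has zero differential, its fixed locus in $N$ is the discrete group $\Gamma$.
Hence $\iota$ is a monomorphism.

We determine the image on geometric points.
Let $u\in N$ and suppose that $ub=hb\sigma(h)^{-1}$ with $h\in LG$.
After $\sigma$-conjugating $ub$ by an element of $N$, we may assume that $h\in yI$ for some $y\in\tW$.
Then $ub\sigma(y)I=ybI$.
The orbits $\Fl^z$ are disjoint, so $b\sigma(y)=yb$ in $\tW$ and $u\in N_y$.
Thus $\theta$ preserves the connected group $N_y$, and Lang's theorem gives $u=a\theta(a)^{-1}$ with $a\in N_y$.
So $ub=ab\sigma(a)^{-1}$, and the image of $\iota$ is the whole basic locus.

Next we show that $\iota$ is quasi-compact.
Since $\pi$ is proper and surjective, we may assume that $P=I$.
Let $j\in J_b(F)$, and write $jI=ayI$ with $a\in N^y$.
This expression is unique and $\theta(j)=j$, so $\theta$ fixes $y\in\tW$ and $a$.
Hence $J_b(F)\subseteq\bigcup_y\Gamma yI$.
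Choose a finite union $Y$ of Schubert varieties with $X\subseteq J_b(F)Y$.
Then $X\subseteq\bigcup_y\Gamma yY$.
The set $yY$ is closed and $\Gm$-stable, so it meets $\Fl^z$ only if it contains $zI$.
For fixed $z$ this happens for finitely many $y$.
Therefore $X\cap\Fl^z$ is covered by the $\Gamma$-translates of a quasi-compact subset.
A quasi-compact open substack of $\Bun^I$ involves only finitely many $z$, so $\iota$ is quasi-compact.

It remains to check the valuative criterion of properness.
Let $R$ be a discrete valuation ring over $k$ with fraction field $Q$.
We have to show that if $a\in N(Q)$ and $u=a\theta(a)^{-1}\in N(R)$, then $a\in N(R)$.
Embed $G$ in some $\SL_d$ over $\F_q$.
For a matrix over $Q[t^{\pm1}]$, let $\|\cdot\|$ be the largest absolute value of its coefficients.
The equation $\sigma(a)=b^{-1}u^{-1}ab$ gives $\|a\|^q\le\|a\|$.
So $\|a\|\le1$, as required.
Thus $\iota$ is a proper monomorphism, and hence a closed immersion.
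\end{proof}

\section{The Newton Stratification}
\label{Newton}
\subsection{The Stratification by Bundle Types}
For $y\in\tW$, let $\cS^y\subset\cS$ be the locus where $gI\in\Fl^y$, and set $\cS^y_{\le w}=\cS^y\cap\cS_{\le w}$.
Put $z=b\sigma(y)\in\tW$.
Moving $gI$ to $yI$, we find that, up to nilpotents,
$$\cS^y_{\le w}=[N_y\backslash D],\qquad D=\{u\in N\mid uzI\in y\Fl_{\le w}\}.$$
So there is a diagram
\begin{equation}
\label{roof}
\cS^y_{\le w}\longleftarrow D\longrightarrow \Fl^z\cap y\Fl_{\le w},
\end{equation}
in which the left arrow is an $N_y$-torsor and the right arrow $u\mapsto uzI$ is a trivial $N_z$-torsor.
The variety on the right is defined without Frobenius, and $\Gm$ acts on it.

\begin{prop}
\label{vanishing}
If $X_w(b)=\emptyset$, then $\cS_w$ is acyclic.
\end{prop}
\begin{proof}
Let $j\colon\Fl_w\to\Fl_{\le w}$ be the inclusion.
We have $C(\cS_w)=R\Gamma(\cS_{\le w},\epsilon^*j_!\Lambda)$.
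Let $\Xi\subset\tW$ be a finite set which is closed under going down in the Bruhat order.
Then $\cS^\Xi=\bigcup_{y\in\Xi}\cS^y_{\le w}$ is open in $\cS_{\le w}$ and of finite type.
An increasing sequence of such substacks exhausts $\cS_{\le w}$.
So it suffices to show that $R\Gamma(\cS^\Xi,\epsilon^*j_!\Lambda)=0$.

By Lemma \ref{local model}, the Verdier dual of $\epsilon^*j_!\Lambda$ is $\epsilon^*Rj_*\Lambda$, up to shift and twist.
By duality it suffices to show that $R\Gamma_c(\cS^\Xi,\epsilon^*Rj_*\Lambda)=0$.
This follows if $R\Gamma_c(\cS^y_{\le w},\epsilon^*Rj_*\Lambda)=0$ for each $y$.

Let $\cK$ be the translate of $Rj_*\Lambda$ to $y\Fl_{\le w}$.
It is $\Gm$-equivariant.
The complexes $\epsilon^*Rj_*\Lambda$ and $\cK$ have the same pullback to $D$, and both arrows in \eqref{roof} are torsors under connected unipotent groups.
Hence, up to shift and twist,
$$R\Gamma_c(\cS^y_{\le w},\epsilon^*Rj_*\Lambda)\cong R\Gamma_c(\Fl^z\cap y\Fl_{\le w},\cK)\cong R\Gamma(\Fl_z\cap y\Fl_{\le w},i_z^!\cK).$$
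The second isomorphism is Theorem \ref{Braden}.
Since $\cK$ is a direct image from $y\Fl_w$, base change gives $i_z^!\cK=0$ unless $\Fl_z$ meets $y\Fl_w$.

Suppose that they meet.
Then $y^{-1}ib\sigma(y)\in IwI$ for some $i\in I$.
By Lang's theorem for $(I,\theta)$, we can write $ib=h^{-1}b\sigma(h)$ with $h\in I$.
Then $hyI$ lies in $X_w(b)\cap\Fl_y$, contrary to the assumption.
\end{proof}

\subsection{Deligne-Lusztig Reduction in Families}
We adapt the reduction method of \cite[\S2.5]{GH10} to the complexes $C(Z)$.
These depend on the boundary of $Z$, so we have to carry out the reduction through proper correspondences.

In this subsection $g$ and $g'$ denote points of $\Fl$.
For $s\in\tS$, the {\it $s$-line} through $g$ is the projective line $\{g'\mid\inv(g,g')\in\{1,s\}\}$.
Call a locally closed subset $\cN\subseteq\cS$ {\it $s$-saturated} if $(g,x)\in\cN$ implies $(g',x)\in\cN$ for all $g'$ on this line.

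\begin{lemm}
\label{reduction}
Let $\cN$ be $s$-saturated, and write $C_u=C(\cS_u\cap\cN)$ for $u\in\tW$.
Let $w\in\tW$ and $w'=sw\sigma(s)$.
\begin{enumerate}[(i)]
\item If $\ell(w')=\ell(w)$, then $C_w\cong C_{w'}$.
\item If $\ell(w')=\ell(w)-2$ and $C_{sw}=C_{w'}=0$, then $C_w=0$.
\end{enumerate}
\end{lemm}
\begin{proof}
In (i) we may assume that $w\ne w'$.
Then $sw<w$ or $sw'<w'$, so by symmetry we may assume that $sw<w$.
In (ii) this inequality is automatic.

Let $\cT$ be the stack of triples $(g,g',x)$ modulo $N$, where $g$ and $g'$ lie on the same $s$-line.
It has two projections $p(g,g',x)=(g,x)$ and $p'(g,g',x)=(g',x)$ to $\cS$, and both are $\bP^1$-bundles.
Write $\phi g=x\sigma(g)$, and define
$$Z=\{(g,g',x)\in\cT\mid (g,x)\in\cS_w\cap\cN,\ \inv(g',\phi g)=sw\}.$$
Over $\cS_w$ we have $\inv(g',\phi g)\in\{w,sw\}$, and the smaller value $sw$ is taken at exactly one point of each fiber of $p$.
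So $C(Z)\cong C_w$ by Lemma \ref{acyclic} (ii).

Since $\ell(w)=\ell(sw)+1$ and $\cN$ is $s$-saturated, we also have
$$Z=\{(g,g',x)\in\cT\mid (g',x)\in\cN,\ g\ne g',\ \inv(g',\phi g)=sw\}.$$
As $g$ runs over a fiber of $p'$, the point $\phi g$ runs bijectively over the $\sigma(s)$-line through $\phi g'$.

In case (i) we have $sw<w'$.
Thus $p'(Z)\subseteq\cS_{w'}\cap\cN$.
Over this set $Z$ is closed, and it meets each fiber in exactly one point.
Hence $C(Z)\cong C_{w'}$.

In case (ii) we have $w'<sw$, and $p'(Z)\subseteq(\cS_{sw}\cup\cS_{w'})\cap\cN$.
Over this set, $Z$ is the complement of the two closed subsets $\{g=g'\}$ and $\{\inv(g',\phi g)=w'\}$.
Each of them meets each fiber in one point.
They coincide over $\cS_{w'}$ and are disjoint over $\cS_{sw}$.
By Lemma \ref{acyclic}, the parts of $Z$ over $\cS_{w'}$ and over $\cS_{sw}$ are both acyclic.
Hence so is $Z$.
\end{proof}

\subsection{Proof of the Main Theorem}
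\begin{theo}
\label{main theo}
Let $P$ be a $\sigma$-stable standard parahoric subgroup, of type $J$.
\begin{enumerate}[(i)]
\item For $w\in{}^J\tW$ and $[c]\ne[b]$, the set $\cM^P_w\cap\cN_{[c]}$ is acyclic.
\item Let $Z\subset\cM^P$ be a closed subset which is a finite union of sets $\cM^P_w\cap\cN_{[c]}$.
Then $H^*(Z,\Lambda)\to H^*(Z\cap\cN_{[b]},\Lambda)$ is an isomorphism.
\end{enumerate}
\end{theo}
\begin{proof}
We first prove (i) for $P=I$, by induction on $\ell(w)$.
The Newton stratum $\cN_{[c]}$ is defined by a condition on $x$ alone, so it is $s$-saturated for every $s$.
Choose $w\to_{\tS}w'$ as in Theorem \ref{minimal}.
If the length drops at some step, the claim follows from Lemma \ref{reduction} and the induction hypothesis.
Otherwise Lemma \ref{reduction} (i) allows us to replace $w$ by $w'$.
Then $\cS_w\cap\cN_{[c]}$ is empty unless $IwI\subseteq[c]$.
If $IwI\subseteq[c]$, then $\cS_w\cap\cN_{[c]}=\cS_w$ and $X_w(b)=\emptyset$, so Proposition \ref{vanishing} applies.

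For general $P$, put $\cN=\pi^{-1}(\cM^P_w\cap\cN_{[c]})$.
This set is $s$-saturated for $s\in J$.
We claim that $\cS_u\cap\cN$ is acyclic for every $u\in\tW$.
By the same induction, now with Theorem \ref{EO}, we may assume that $IuI$ lies in a single set $G_{w'}$.
Then $\cS_u\cap\cN$ is empty if $w'\ne w$, and equals $\cS_u\cap\cN_{[c]}$ if $w'=w$.
So the claim follows from the case $P=I$.
The set $\cN$ is filtered by finitely many of the $\cS_u\cap\cN$, so it is acyclic.
Now Lemma \ref{acyclic} (iii) gives (i).

For (ii), order the pieces of $Z\setminus\cN_{[b]}$ compatibly with the length of $w$ and the partial order on $[c]$.
This gives a finite filtration by closed subsets whose successive differences are acyclic.
So $Z\setminus\cN_{[b]}$ is acyclic, and Lemma \ref{acyclic} (i) gives $C(Z)\cong C(Z\cap\cN_{[b]})$.
Both sets are closed, which proves (ii).
\end{proof}

Together with Proposition \ref{uniformization}, this proves Theorem \ref{thmA}.
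In the superbasic case it gives a smooth irreducible model for each $X_w(b)$.
As before, the superscript $\circ$ denotes the locus where $\det g$ has valuation $0$.

\begin{coro}
Let $G=\GL_n$ and $b=\tau^m$ with $m$ coprime to $n$, and let $w\in W_a\tau^m$.
Then $\cS_w^\circ$ is smooth and irreducible of dimension $\ell(w)$, and it contains the Richardson variety $\Fl^{b}\cap\Fl_w$ as a dense open subset.
Moreover $R\Gamma_c(X_w(b)^\circ,\Lambda)\cong C(\cS_w^\circ)$, and $X_{\le w}(b)^\circ$ is connected.
\end{coro}
\begin{proof}
By Lemma \ref{local model}, $\cS_w^\circ$ is smooth of pure dimension $\ell(w)$ and dense in $\cS_{\le w}^\circ$.
Let $y\in W_a$ and $z=by$.
Since $\ell(y)=\ell(z)$, the diagram \eqref{roof} shows that $\cS^y\cap\cS_w$ has the dimension of $\Fl^z\cap y\Fl_w$.
Suppose that this dimension is $\ell(w)$.
Then the closure of $\Fl^z$ contains $y\Fl_{\le w}$, and hence $ybI$.
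So $by\le yb$, and therefore $by=yb$.
The descent set of $y$ is then a proper subset of $\tS$ stable under $b$, so it is empty and $y=1$.
For $y=1$, both arrows in \eqref{roof} are isomorphisms.
This proves the first assertion.

Here $\Gamma$ is trivial, and $X_{\le w}(b)^\circ$ is projective because $J_b(F)\subseteq\bigcup_j\tau^jI$.
So the remaining assertions follow from Theorem \ref{main theo} and Proposition \ref{uniformization}.
\end{proof}

\section{Pure $t$-Motives}
\label{motives}
From now on $G=\GL_n$ and $b=\tau^m$, where $m>0$ is coprime to $n$.

\subsection{Semi-Modules and Markings}
For a semi-module $A$ for $m,n$, put $\bar A=A\setminus(n+A)$.
This is a system of representatives modulo $n$.
Following \cite{JO}, we call $A$ {\it normalized} if the sum of the elements of $\bar A$ is $n(n-1)/2$.
Every semi-module has exactly one normalized translate.
For $a\in\bar A$, define $a^+\in\bar A$ and $\vph(a)\ge0$ by
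$$a+m=a^++\vph(a)n.$$
Since $m$ and $n$ are coprime, $a\mapsto a^+$ is an $n$-cycle on $\bar A$.
We have $\sum_a\vph(a)=m$.

Let $R$ be an $\F_q$-algebra and $\vt\in R$.
In this section $z$ denotes $t-\vt$.

\begin{defi}
A {\it $t$-motive} of rank $n$ and dimension $m$ over $R$ is a locally free $R[t]$-module $M$ of rank $n$ with a $\sigma$-semilinear map $\phi\colon M\to M$, such that the cokernel of $\sigma^*M\to M$ is locally free of rank $m$ over $R$ and is killed by a power of $z$.
It is {\it minuscule} if this cokernel is killed by $z$.
Put $M_\infty=M\otimes_{R[t]}R((t^{-1}))$.
If $R$ is a field, then $M$ is {\it pure} if $M_\infty$ contains an $R[[t^{-1}]]$-lattice $\cL$ such that $\phi^i\cL$ generates $t^j\cL$ for some $i,j>0$.
\end{defi}

\begin{defi}
\label{marking}
A {\it marking} of $M$ is an increasing chain of $R[[t^{-1}]]$-lattices $\cL_i\subset M_\infty$ $(i\in\Z)$, with $\cL_i/\cL_{i-1}$ free over $R$ on one given generator $\gamma_i$, such that
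$$t\cL_i=\cL_{i+n},\qquad t\gamma_i=\gamma_{i+n},\qquad \phi\cL_i\subseteq\cL_{i+m},\qquad\phi\gamma_i=\gamma_{i+m}.$$
An element of $\cL_i\setminus\cL_{i-1}$ has {\it degree} $i$, and it is {\it monic} if its class is $\gamma_i$.
Over a field, the degrees of the non-zero elements of $M$ form a semi-module.
We require it to be normalized at every point of $\Spec R$.
\end{defi}

De Jong and Oort attach a semi-module to a lattice by taking orders of vanishing at $0$.
Definition \ref{marking} does the same with orders of poles at $\infty$.

Let $\Delta\subset\Gm^n$ be the finite \'etale group of tuples $(\zeta_i)_{i\in\Z/n}$ with $\zeta_{i+m}=\zeta_i^q$.
Its group of geometric points is identified with $\F_{q^n}^\times$ by $\zeta_0$.
It acts on markings by $\gamma_i\mapsto\zeta_i\gamma_i$.

\begin{lemm}
\label{markings exist}
A $t$-motive over an algebraically closed field has a marking if and only if it is pure.
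In this case $\Delta$ acts simply transitively on its markings.
\end{lemm}
\begin{proof}
Given a marking, $\phi^n\cL_0$ generates $t^m\cL_0$, so $M$ is pure.
Conversely, let $M$ be pure.
Then $M_\infty$ is isoclinic, and $\det\phi$ is a constant multiple of $z^m$.
By the Dieudonn\'e-Manin classification, $M_\infty$ has a basis $v_0,\ldots,v_{n-1}$ such that $\phi v_i=v_{i+m}$ for all $i$, where $v_{i+n}=tv_i$.
After a shift of the indices this defines a marking.

Choose $j>0$ and $i$ with $in+jm=-1$.
For any marking, $t^i\phi^j$ lowers degrees by exactly $1$.
A lattice stable under this operator contains elements of all degrees below its maximal one, so it belongs to the chain of the marking.
Hence two markings have the same chain up to a shift, and the normalization forces the shift to be zero.
Their generators then differ by a unique element of $\Delta$.
\end{proof}

\subsection{Normal Forms}
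Let $A$ be a normalized semi-module.
An {\it adapted basis of type $A$} of a marked motive $M$ is an $R[t]$-basis $e=(e_a)_{a\in\bar A}$ with $e_a$ monic of degree $a$.
Over a field, $M$ has such a basis for exactly one $A$, namely its set of degrees.
If $M$ has an adapted basis of type $A$, then every non-zero element of $M$ has degree in $A$, and any family of monic elements of $M$ of degrees $a\in\bar A$ is again an adapted basis.

Let $V_R=\bigoplus_{i\in\Z}Rf_i$, with $zf_i=f_{i+n}$.
Let $Y_A(R)$ be the set of $R[z]$-submodules $M\subset V_R$ which contain $f_i$ for all $i\in m+A$ and have an $R[z]$-basis of the form
\begin{equation}
\label{reduced}
e_a=f_a+\sum_{i<a,\ i\notin A}y_{a,i}f_i\qquad(a\in\bar A).
\end{equation}
This is the reduced Gr\"obner basis of $M$, and it is unique.
Over a field we recover the variety $Y_A$ of \S\ref{introduction}.
We make $M\in Y_A(R)$ into a marked motive by letting $t$ act as $z+\vt$, declaring $f_i$ to be monic of degree $i$, and setting
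$$\phi e_a=f_{a+m}\qquad(a\in\bar A).$$
The cokernel of $\sigma^*M\to M$ is $M/\langle f_i\mid i\in m+A\rangle$.
It is free of rank $|A\setminus(m+A)|=m$ over $R$, and $z$ is nilpotent on it.

\begin{theo}
\label{normal form}
A marked motive over $R$ which has an adapted basis of type $A$ is isomorphic to exactly one element of $Y_A(R)$, and the isomorphism is unique.
\end{theo}
\begin{proof}
Let $e$ be an adapted basis of $M$.
Define
$$f_{a+m+jn}=z^j\phi e_a\qquad(a\in\bar A,\ j\in\Z).$$
The map $\sigma^*M\to M$ becomes an isomorphism after inverting $z$.
So the $f_i$ form an $R$-basis of $M[z^{-1}]$, and $f_i$ is monic of degree $i$.
We have
\begin{equation}
\label{splitting}
M[z^{-1}]=M\oplus\bigoplus_{i\notin A}Rf_i,
\end{equation}
and neither projection increases degrees.
Indeed, the two summands have no degree in common.
Moreover, any element can be reduced to degree less than $\min A$ by subtracting elements of the summands, and it then lies in the second one.

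For $a\in\bar A$, let $\Psi(e)_a$ be the projection of $f_a$ to $M$.
Then $\Psi(e)$ is an adapted basis, and it has the shape of the right hand side of \eqref{reduced}.
Isomorphisms from $M$ to elements of $Y_A(R)$ correspond bijectively to the adapted bases $e$ with $\Psi(e)=e$.
So we have to show that $\Psi$ has exactly one fixed point.
It suffices to show that some power of $\Psi$ is constant.

Let $d\ge1$.
Say that two adapted bases $e,e'$ {\it agree to depth $d$} if $e_a-e'_a\in\cL_{a-d}$ for all $a$.
In this case, call $a\in\bar A$ {\it good} for $(e,e')$ if $e_a-e'_a\in\cL_{a-d-1}$.
The element $\min A$ is always good, because $M$ has no elements of smaller degree.
We claim that $\Psi(e),\Psi(e')$ agree to depth $d$, and that $a^+$ is good for them whenever $a$ is good for $(e,e')$.

Let $f'_i$ be the elements attached to $e'$.
We have $f_i-f'_i\in\cL_{i-d}$ for all $i$.
If $a$ is good and $i\equiv a+m\pmod n$, then $f_i-f'_i\in\cL_{i-d-1}$.
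Put $c=a^+$, and write $\Psi(e')_c=f'_c+\sum y'_if'_i$, where the sum is over $i<c$ with $i\notin A$.
Then $\Psi(e)_c-\Psi(e')_c$ is the projection to $M$, along \eqref{splitting}, of
$$(f_c-f'_c)+\sum y'_i(f_i-f'_i).$$
This element lies in $\cL_{c-d}$, and it lies in $\cL_{c-d-1}$ if $a$ is good.
This proves the claim.

Since $a\mapsto a^+$ is an $n$-cycle, every element of $\bar A$ is good after $n$ applications of $\Psi$.
So $\Psi^n(e),\Psi^n(e')$ agree to depth $d+1$.
Any two adapted bases agree to depth $1$, and two bases which agree to a depth greater than $\max\bar A-\min A$ are equal.
Hence a power of $\Psi$ is constant.
\end{proof}

The torus $\Gm^n$ acts on $Y_A$ by rescaling the $f_i$.
If the marking is changed by $\zeta\in\Delta$, then the fixed point $e$ of $\Psi$ becomes $(\zeta_ae_a)$, and $f_i$ becomes $\zeta_if_i$.
So $\Delta$ acts on $Y_A$ through this torus.

\begin{coro}
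\label{classification}
Over an algebraically closed field $E$, the groupoid of pure $t$-motives of rank $n$ and dimension $m$ is $\bigsqcup_A[Y_A(E)/\Delta(E)]$, where $A$ runs over the normalized semi-modules.
Over a finite field $\F_{q^s}$ we have
$$\sum_M\frac1{|\Aut M|}=\sum_A|Y_A(\F_{q^s})|.$$
Both statements remain true if the Jordan type of $z$ on the cokernel is prescribed on the two sides.
\end{coro}
\begin{proof}
The first statement follows from Lemma \ref{markings exist} and Theorem \ref{normal form}.
By Galois descent, the groupoid over $\F_{q^s}$ is $\bigsqcup_A[Y_A/\Delta](\F_{q^s})$.
By Hilbert's Theorem 90, the twist of $Y_A$ by any $\Delta$-torsor is isomorphic to $Y_A$.
There are $|\Delta(\F_{q^s})|$ such torsors, and each has $|\Delta(\F_{q^s})|$ automorphisms.
This gives the formula.
All the constructions preserve the Jordan type.
\end{proof}

\subsection{The Minuscule Case}
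Assume that $m<n$.
An element $M\in Y_A(R)$ is minuscule if and only if $zM\subseteq\langle f_i\mid i\in m+A\rangle$.
This forces $n+A\subseteq m+A$, which means that $\vph$ takes only the values $0$ and $1$.
We call such an $A$ a semi-module for $\omega_m$, and put
\begin{align*}
\cV^+(A)&=\{(a,c)\in\bar A\times\bar A\mid\vph(a)=1,\ \vph(c)=0,\ c>a\},\\
\cV^-(A)&=\{(a,c)\in\bar A\times\bar A\mid\vph(a)=1,\ \vph(c)=0,\ c<a\}.
\end{align*}
Then $|\cV^+(A)|+|\cV^-(A)|=m(n-m)$.
We recall the description of the semi-module stratification.

\begin{prop}
\label{known paving}
The semi-module strata of $X_{\omega_m}(b)^\circ$ are indexed by the normalized semi-modules $A$ for $\omega_m$.
The stratum of $A$ has dimension $|\cV^+(A)|$.
There are $c_i$ strata of dimension $i$, and $\frac1n\binom nm$ strata in total.
\end{prop}
\begin{proof}
For the strata and their dimensions, see \cite{JO} and \cite[Theorem 4.3]{Viehmann}.
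For the count, see \cite[Proposition 1.6 \& Theorem 4.16]{HV18} (cf.\ \cite{GM}).
\end{proof}

For minuscule $M$, the basis \eqref{reduced} involves only the $f_i$ with $i+n\in m+A$.
Among these indices, those outside $A$ are the $c+m-n$ with $c\in\bar A$ and $\vph(c)=0$.
Moreover $e_{c^+}=f_{c+m}$ if $\vph(c)=0$, because $f_{c+m}\in M$.
So the normal form reads
\begin{equation}
\label{explicit}
\begin{aligned}
\phi e_c&=e_{c^+}&&(\vph(c)=0),\\
\phi e_a&=(t-\vt)e_{a^+}+\sum_{(a,c)\in\cV^-(A)}x_{a,c}\,e_{c^+}&&(\vph(a)=1).
\end{aligned}
\end{equation}
Conversely, any $x_{a,c}\in R$ define a minuscule element of $Y_A(R)$.
Thus the minuscule locus of $Y_A$ is the affine space $\A^{|\cV^-(A)|}$.

\begin{exam}
For $m=1$ the only normalized semi-module is $\N$, and \eqref{explicit} is the usual equation of a Drinfeld module with leading coefficient $1$.
For $n=5$ and $m=2$ there are two semi-modules for $\omega_2$.
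The semi-module $\N$ gives a family with six parameters.
The other one has $\bar A=\{-1,1,2,3,5\}$ and gives
\begin{gather*}
\phi e_{-1}=e_1,\qquad\phi e_1=e_3,\qquad\phi e_3=e_5,\\
\phi e_2=(t-\vt)e_{-1}+x_1e_1+x_2e_3,\qquad
\phi e_5=(t-\vt)e_2+x_3e_1+x_4e_3+x_5e_5.
\end{gather*}
So the moduli space is $\A^6\sqcup\A^5$, while its basic locus at $\vt=0$ is a curve with strata of dimensions $0$ and $1$.
\end{exam}

Let $\cA$ be the stack over $\A^1=\Spec\F_q[\vt]$ of marked minuscule $t$-motives of rank $n$ and dimension $m$.

\begin{theo}
\label{paving}
\begin{enumerate}[(i)]
\item The stack $\cA$ is an algebraic space of finite type, smooth over $\A^1$ of relative dimension $m(n-m)$.
It is paved by subspaces $\cA^A\cong\A^{|\cV^-(A)|}\times\A^1$, indexed by the normalized semi-modules for $\omega_m$.
\item Every geometric fiber $\cA_\vt$ is irreducible and rational, and has no odd cohomology.
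The closures of its $c_i$ cells of codimension $i$ give bases of $\mathrm{CH}^i(\cA_\vt)$ and of $H^{2i}(\cA_\vt,\Z_l(i))$.
There is a ring isomorphism $H^*(\cA_\vt,\Z_l)\cong H^*(X_{\omega_m}(b)^\circ,\Z_l)$.
\item For $\vt\in\F_{q^s}$, the pure minuscule $t$-motives over $\F_{q^s}$ satisfy
$$\sum_M\frac1{|\Aut M|}=\sum_ic_i\,q^{s(m(n-m)-i)}.$$
\end{enumerate}
\end{theo}
\begin{proof}
The triple $(M,\cL_\bullet,\gamma_\bullet)$ is a point of $\Bun^K$, which is defined over $\F_q$.
The argument of Lemma \ref{local model} applies with the leg at $\vt$ in place of $0$.
It shows that $\cA$ is a Deligne-Mumford stack of finite type over $\Bun^K\times\A^1$.
It also shows that deforming $M$ amounts to deforming the rank $m$ summand $M/\sigma^*M$ of $z^{-1}\sigma^*M/\sigma^*M$.
So $\cA$ is smooth over $\A^1$ of relative dimension $m(n-m)$.

The $N$-orbits in $\Gr$ stratify $\Bun^K$.
A family lies in the stratum with set of degrees $A$ exactly when it has an adapted basis of type $A$ \'etale locally.
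Let $\cA^A$ be the inverse image of this stratum.
By the uniqueness in Theorem \ref{normal form}, the local normal forms glue, so \eqref{explicit} gives $\cA^A\cong\A^{|\cV^-(A)|}\times\A^1$.
There are finitely many such strata, and their points have no automorphisms.
This proves (i).

We can order the strata so that all initial unions are open.
The Gysin sequences then show that $\cA_k$ and $\cA_\vt$ have no odd cohomology, and that the closures of the cells give a basis of the even cohomology.
These closures generate the Chow groups, and they are independent there because their cohomology classes are.
The cell $\cA^A_\vt$ has codimension $|\cV^+(A)|$, so the ranks are given by Proposition \ref{known paving}.
Since $c_0=1$, each fiber contains a dense affine space.

The strata are smooth over $\A^1$, so the Gysin sequences are compatible with restriction to a geometric fiber.
Hence $H^*(\cA_k,\Z_l)\to H^*(\cA_\vt,\Z_l)$ is a ring isomorphism for every $\vt$, and it remains to treat $\vt=0$.
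To a point $(gK,x)$ of $\cM_{\omega_m}^\circ$ over $R$ we attach
$$M=R[t^{\pm1}]^n\cap gR[[t]]^n,\qquad\phi=x\sigma,$$
with $v_i$ monic of degree $i$.
The condition $x\in N\tau^m$ says that this is a marking, and $N$ is the group of changes of trivialization which preserve it.
So $\cM_{\omega_m}^\circ\cong\cA_0$.
Since $\Gamma$ is trivial, Theorem \ref{thmA} gives $H^*(\cA_0,\Z/l^r)\cong H^*(X_{\omega_m}(b)^\circ,\Z/l^r)$ for all $r$.
Passing to the limit proves (ii).

Finally, by Corollary \ref{classification} the sum in (iii) equals $\sum_Aq^{s|\cV^-(A)|}$.
So (iii) follows from Proposition \ref{known paving}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Anderson} G. Anderson, \emph{$t$-motives}, Duke Math. J. \textbf{53} (1986).
\bibitem{AH} E. Arasteh Rad and U. Hartl, \emph{Uniformizing the moduli stacks of global $G$-shtukas}, Int. Math. Res. Not. (2021).
\bibitem{AGKRRV} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum and Y. Varshavsky, \emph{Automorphic functions as the trace of Frobenius}, arXiv:2102.07906.
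\bibitem{BBMY} R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen and Z. Yun, \emph{Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers}, arXiv:2209.14695.
\bibitem{Braden} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003).
\bibitem{CHL} M. A. de Cataldo, T. Haines and L. Li, \emph{Frobenius semisimplicity for convolution morphisms}, Math. Z. \textbf{289} (2018).
\bibitem{CV} M. Chen and E. Viehmann, \emph{Affine Deligne-Lusztig varieties and the action of $J$}, J. Algebraic Geom. \textbf{27} (2018).
\bibitem{Faltings} G. Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. \textbf{5} (2003).
\bibitem{GM} E. Gorsky and M. Mazin, \emph{Compactified Jacobians and $q,t$-Catalan numbers, I}, J. Combin. Theory Ser. A \textbf{120} (2013).
\bibitem{GH10} U. G\"ortz and X. He, \emph{Dimensions of affine Deligne-Lusztig varieties in affine flag varieties}, Doc. Math. \textbf{15} (2010).
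\bibitem{GH15} U. G\"ortz and X. He, \emph{Basic loci of Coxeter type in Shimura varieties}, Camb. J. Math. \textbf{3} (2015).
\bibitem{GL} A. Grishkov and D. Logachev, \emph{Introduction to Anderson $t$-motives: a survey}, arXiv:2008.10657.
\bibitem{HV18} P. Hamacher and E. Viehmann, \emph{Irreducible components of minuscule affine Deligne-Lusztig varieties}, Algebra Number Theory \textbf{12} (2018).
\bibitem{HV20} P. Hamacher and E. Viehmann, \emph{Finiteness properties of affine Deligne-Lusztig varieties}, Doc. Math. \textbf{25} (2020).
\bibitem{Hartl} U. Hartl, \emph{Uniformizing the stacks of abelian sheaves}, in Number fields and function fields: two parallel worlds, Progr. Math. \textbf{239}, Birkh\"auser, 2005.
\bibitem{HaV} U. Hartl and E. Viehmann, \emph{The Newton stratification on deformations of local $G$-shtukas}, J. Reine Angew. Math. \textbf{656} (2011).
\bibitem{He11} X. He, \emph{Closure of Steinberg fibers and affine Deligne-Lusztig varieties}, Int. Math. Res. Not. (2011).
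\bibitem{He14} X. He, \emph{Geometric and homological properties of affine Deligne-Lusztig varieties}, Ann. of Math. \textbf{179} (2014).
\bibitem{HN} X. He and S. Nie, \emph{Minimal length elements of extended affine Weyl groups}, Compos. Math. \textbf{150} (2014).
\bibitem{HNY} J. Heinloth, B. C. Ng\^o and Z. Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. \textbf{177} (2013).
\bibitem{JO} A. J. de Jong and F. Oort, \emph{Purity of the stratification by Newton polygons}, J. Amer. Math. Soc. \textbf{13} (2000).
\bibitem{LO} Y. Laszlo and M. Olsson, \emph{The six operations for sheaves on Artin stacks I: finite coefficients}, Publ. Math. IH\'ES \textbf{107} (2008).
\bibitem{Rapoport} M. Rapoport, \emph{A guide to the reduction modulo $p$ of Shimura varieties}, Ast\'erisque \textbf{298} (2005).
\bibitem{RR} M. Rapoport and M. Richartz, \emph{On the classification and specialization of $F$-isocrystals with additional structure}, Compos. Math. \textbf{103} (1996).
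\bibitem{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. \textbf{141}, Princeton Univ. Press, 1996.
\bibitem{Richarz} T. Richarz, \emph{Spaces with $\Gm$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. \textbf{28} (2019).
\bibitem{Shimada} R. Shimada, \emph{The Ekedahl-Oort stratification and the semi-module stratification}, arXiv preprint, 2023.
\bibitem{Varshavsky} Y. Varshavsky, \emph{Moduli spaces of principal $F$-bundles}, Selecta Math. \textbf{10} (2004).
\bibitem{Viehmann} E. Viehmann, \emph{The dimension of some affine Deligne-Lusztig varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{39} (2006).
\bibitem{Zhu} X. Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.
\end{thebibliography}
\end{document}
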